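\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}{Claim}
\newenvironment{subproof}{\begin{proof}[Subproof]}{\end{proof}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}
\title{Polynomial on-line colouring of $P_5$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that graphs with no induced five-vertex path can be coloured on-line, by a deterministic algorithm, with a number of colours polynomial in their clique number. The previous bound, obtained by Kierstead, Penrice, and Trotter in 1995, was exponential. No longer path can be excluded instead, since it is known that no bound exists at all for the six-vertex path.
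\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History and the main result}
Our graphs are finite, with no loops or parallel edges. We write $\chi(G)$ and $\omega(G)$ for the chromatic and clique numbers of $G$, and $P_t$ for the path with $t$ vertices. A graph is \emph{$P_t$-free} if none of its induced subgraphs is isomorphic to $P_t$.

In \emph{on-line colouring}, an adversary reveals a graph one vertex at a time, together with the edges to the earlier vertices. Each vertex must at once be given a colour different from those of its earlier neighbours, and this colour can never be changed. A class of graphs is \emph{on-line $\chi$-bounded} if there are a function $f$ and a deterministic on-line algorithm that uses at most $f(\omega(G))$ colours on every $G$ in the class, in every order of arrival. We then call $f$ an \emph{on-line binding function} for the class.

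For excluded paths, the boundary was located by Gy\'arf\'as and Lehel. The greedy algorithm colours $P_4$-free graphs optimally, while $P_6$-free graphs are not on-line $\chi$-bounded, even if they are bipartite~\cite{GL88}. They settled the remaining case in~\cite{GL91}.

\begin{theorem}[Gy\'arf\'as--Lehel]\label{thm:GL}
The class of $P_5$-free graphs is on-line $\chi$-bounded.
\end{theorem}

Thus $P_5$ is the only path for which the growth rate of the best on-line binding function is in question. The known estimates are far apart:
\begin{itemize}
\item $(4^{\omega}-1)/3$ colours suffice, by Kierstead, Penrice, and Trotter~\cite{KPT}; and
\item $\binom{\omega+1}{2}$ colours can be forced, even if induced four-cycles are also excluded, by Cie\'slik~\cite{Cie}.
\end{itemize}
This leaves open whether the correct growth is polynomial, exponential, or in between. We show that it is polynomial.

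\begin{theorem}\label{thm:online}
There are a constant $d$ and a deterministic on-line algorithm that colours every $P_5$-free graph $G$ with at most $\omega(G)^d$ colours.
\end{theorem}

The algorithm needs no advance information about $\omega(G)$ or the number of vertices. As in the work cited above, we place no restriction on running time.

\subsection{Connections to off-line colouring}
Even off-line, a polynomial bound is recent. Gy\'arf\'as~\cite{Gya} proved an exponential bound on the chromatic number of $P_t$-free graphs. For $P_5$, this was improved to a quasi-polynomial by Scott, Seymour, and Spirkl~\cite{SSS}, and to a polynomial by Nguyen~\cite{Ngu}. Very recently, Huang and Zhou~\cite{HZ} obtained a polynomial bound for $P_7$, and Zhou, Huang, and Zhou~\cite{ZHZ} a quasi-polynomial bound for every path. These arguments choose extremal sets in the whole graph, which an on-line algorithm cannot do.

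Theorem~\ref{thm:online} contains the main theorem of~\cite{Ngu}. The proof there relies on the Erd\H os--Hajnal property of $P_5$~\cite{NSS}. Ours uses neither result. Its only external ingredient is Theorem~\ref{thm:GL}, applied when the clique number is bounded by a constant. Techniques shared with earlier papers are credited where they appear.

\section{Preliminaries and proof overview}\label{sec:overview}

Let $N(v)$ denote the neighbourhood of $v$, and let $[n]:=\{1,\ldots,n\}$. We identify a set of vertices with the subgraph that it induces. Two disjoint sets are \emph{complete} if all edges between them are present, and \emph{anticomplete} if none is. A vertex $v\notin X$ is \emph{mixed} on $X$ if it is neither complete nor anticomplete to $X$. Part (a) of the next lemma is folklore, and part (b) is the cutset argument of~\cite[Sections 2.2 and 4]{Ngu}, stated for cliques.

\begin{lemma}\label{lem:mixed}
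Let $G$ be $P_5$-free, with $\omega(G)\le k$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item No vertex is mixed on each of two anticomplete connected sets. Hence a vertex with neighbours in both sets is complete to one of them.
\item If $Z,Z'$ are anticomplete nonempty cliques, each of size at least $(1-\eps)k$, then there is a set $T$ disjoint from $Z\cup Z'$, with $\omega(T)\le2\eps k$, such that $Z,Z'$ lie in different components of $G\setminus T$.
\end{enumerate}
\end{lemma}
\begin{proof}
A vertex mixed on a connected set is mixed on one of its edges, and a vertex mixed on two anticomplete edges is the middle of an induced $P_5$. This gives (a). For (b), take a minimal separating set $T$. Each vertex of $T$ has neighbours in the components containing $Z$ and $Z'$, so it is complete to $Z$ or to $Z'$ by (a). Each of these two kinds has clique number at most $\eps k$.
\end{proof}

\subsection{Schemes and labellings}
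An \emph{input} is a $P_5$-free graph with an order of arrival. For real $k\ge1$, it is a \emph{$k$-input} if its clique number is at most $k$. An input may carry \emph{labellings}, in which case the labels of a vertex are revealed when it arrives. A subset of an input is again an input, with the inherited order and labels. A family of inputs is \emph{hereditary} if it is closed under taking subsets.

A \emph{scheme} for a family of $k$-inputs is an on-line algorithm that puts each vertex into one of $n$ \emph{boxes}, so that the $i$th box has clique number at most $t_i$. The number $n$ and the \emph{capacities} $t_1,\ldots,t_n\le k$ are fixed in advance. Boxes of capacity less than $1$ are empty and will always be discarded. For $E\ge0$, the \emph{$E$-weight} of the scheme is $\sum_i(t_i/k)^E$; thus the $0$-weight is the number of boxes.

For $D\ge2$, a \emph{$D$-reduction} is a scheme with all capacities at most $(1-1/D)k$ and with $D$-weight at most $1$. Raising the exponent shows the following.
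\begin{equation}\label{eq:raise}
\parbox{0.86\textwidth}{\emph{For all $c>0$, $E$, and $M$ there exists $D$ such that every scheme with capacities at most $(1-c)k$ and $E$-weight at most $M$ is a $D$-reduction.}}
\end{equation}

\begin{lemma}\label{lem:iterate}
Let $\F$ be hereditary and let $\tau\ge1$. Suppose that the $k$-inputs in $\F$ have a $D$-reduction for every $k\ge\tau$. Then for every $k\ge1$ they have a scheme with capacities at most $\min(k,\tau)$ and $D$-weight at most $1$. For all $E\ge0$, its $(D+E)$-weight is at most $(\tau/k)^E$.
\end{lemma}
\begin{proof}
Start with one box of capacity $k$. While some box has capacity $t\ge\tau$, subdivide it by the $D$-reduction for $t$-inputs. The sum of the $D$th powers of the capacities never increases, and the process ends because capacities shrink geometrically.
\end{proof}

A \emph{class} of a labelling is the set of vertices with a given label. The \emph{width} of a labelling is the largest size of a clique within one class. Its \emph{span} is the largest size of a clique meeting at most four classes. We say that a labelling is:
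\begin{itemize}
\item \emph{$p$-rooted} if there is no induced path $z_1\text-\cdots\text-z_p$ such that $z_1$ arrives before all of $z_2,\ldots,z_p$ and has a label different from all of theirs; and
\item \emph{square-free} if no induced four-cycle has four different labels.
\end{itemize}
Every labelling of an input is $5$-rooted, and the classes of a $2$-rooted labelling are pairwise anticomplete. Rootedness is a version, for the order of arrival, of the condition $(\mathcal P_k)$ of Zhou, Huang, and Zhou~\cite{ZHZ}, who also use induction on the length of the path. Both are forms of the path argument of Gy\'arf\'as~\cite{Gya}.

We derive Theorem~\ref{thm:online} from the following.

\begin{theorem}\label{thm:main}
For all $p\in\{2,3,4,5\}$ and $\gamma\in(0,\frac12]$ there exists $D$ such that, for all $t\ge1$ and $k\ge t/(1-\gamma)$, the $k$-inputs carrying a $p$-rooted labelling of span at most $t$ have a $D$-reduction.
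\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:online}, assuming Theorem~\ref{thm:main}]
Give all vertices different labels. This labelling is $5$-rooted and has span at most $4$. Apply Theorem~\ref{thm:main} with $\gamma=\frac12$ and $t=4$, and then Lemma~\ref{lem:iterate} with $\tau=8$. For every $k$ we obtain a scheme for all $k$-inputs with capacities $t_i\in[1,8]$ and $\sum_it_i^D\le k^D$. It has at most $k^D$ boxes. By Theorem~\ref{thm:GL}, each box can be coloured on-line with a constant number $C$ of colours. So $k$-inputs can be coloured on-line with $Ck^D$ colours.

Now suppose that no bound $k$ is given. Use one reserved colour while the graph is edgeless. Colour the vertices that arrive while the clique number lies in $(2^{j-1},2^j]$ by the algorithm for $k=2^j$, using a separate palette for each $j\ge1$. If $\omega(G)\ge2$, the total is at most $1+2C(2\omega(G))^D\le\omega(G)^d$ for a suitable constant $d$.
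\end{proof}

The next three subsections state the three lemmas behind Theorem~\ref{thm:main}.

\subsection{Inputs without large anticomplete cliques}
A $k$-input is \emph{$\eps$-cohesive} if it has no two anticomplete cliques that both have size at least $(1-\eps)k$.

\begin{lemma}\label{lem:cohesive}
For every $\eps\in(0,\frac1{100}]$ there exists $M$ such that, for all $k\ge4$, the $\eps$-cohesive $k$-inputs have a scheme with capacities at most $(1-\eps/10)k$ and $75$-weight at most $M$.
\end{lemma}

Here we maintain an almost maximum clique, and compare vertices by their sets of nonneighbours in it. Each vertex passes through a sequence of scales $y$. At each scale it either enters one of $\operatorname{poly}(1/y)$ boxes of capacity $yk$, or it is found to lie in a clique of size $yk$ whose members have nearly the same nonneighbours. Such cliques make it possible to use fewer boxes at the next scale. Nguyen's off-line proof~\cite{Ngu} also treats large anticomplete pairs separately, and also uses a sequence of scales in which each is a fixed power of the one before.

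\subsection{Decomposing into cohesive classes}
A general input may contain arbitrarily many large anticomplete cliques, and these must share their boxes. Our second lemma labels the vertices so that each class is cohesive, runs a scheme on every class, and merges corresponding boxes. A merged box may have large cliques, but it carries a more restrictive labelling than the input did.

\begin{lemma}\label{lem:decomp}
For every $\gamma\in(0,\frac12]$ there exist $\theta\in(0,10^{-12}]$ and $k_0\ge4$ with the following property. Let $k\ge k_0$, $p\in\{3,4,5\}$, $E\ge0$, and $M\ge1$. Let $\F$ be a hereditary family of $k$-inputs. Suppose that for each $\eps\in\{\frac1{100}\}\cup\{\frac12\theta^j:j\in[4]\}$, the $\eps$-cohesive members of $\F$ have a scheme with capacities at most $(1-\eps/10)k$ and $E$-weight at most $M$.

Then there are finite sequences $(a_i)$ and $(b_i)$ of numbers at least $1$, with
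\[\sum_i(a_i/k)^E\le M,\qquad\sum_i(b_i/k)^{4E}\le(4^EM)^4,\qquad b_i\le(1-\theta^4/40)k,\]
and an on-line algorithm as follows. Given a member of $\F$ with a $p$-rooted labelling of span at most $(1-\gamma)k$, it partitions the vertices into sets $O$, $L$, $A_i$, $B_i$, and gives new labels to the vertices of the $A_i$ and $B_i$, so that:
\begin{itemize}
\item $\omega(O),\omega(L)\le(1-\theta^5/2)k$;
\item $\omega(A_i)\le(1-\frac1{2000})k$, and the new labelling of $A_i$ is square-free with width at most $a_i$; and
\item the new labelling of $B_i$ is $(p-1)$-rooted with span at most $b_i$.
\end{itemize}
\end{lemma}

\subsection{Square-free labellings}
The sets $B_i$ are handled by induction on $p$. For the sets $A_i$ we use the following.

\begin{lemma}\label{lem:square}
There exists $\delta>0$ such that, for all $t\ge1$ and $k\ge t/\delta$, the $k$-inputs carrying a square-free labelling of width at most $t$ have a scheme with at most $1/\delta$ boxes, each of capacity $(1-\delta)k$.
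\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Lemmas~\ref{lem:cohesive}, \ref{lem:decomp}, and~\ref{lem:square}]
We use induction on $p$. By~\eqref{eq:raise}, it suffices to find a scheme with capacities at most $(1-c)k$ and bounded weight for some exponent, where all constants depend only on $p$ and $\gamma$. If $p=2$, every clique lies in one class, so a single box of capacity $t\le(1-\gamma)k$ suffices.

Let $p\ge3$, and take $\theta,k_0$ from Lemma~\ref{lem:decomp}. If $k<k_0$, then Theorem~\ref{thm:GL} gives a scheme with boundedly many boxes of capacity $1\le(1-\gamma)k$. So let $k\ge k_0$. By Lemma~\ref{lem:cohesive}, we may apply Lemma~\ref{lem:decomp} to the family of all $k$-inputs, with $E=75$ and some $M=M(\gamma)$. Each of $O$ and $L$ becomes one box.

By Lemma~\ref{lem:square} and~\eqref{eq:raise}, Lemma~\ref{lem:iterate} applies to $A_i$ with $\tau=a_i/\delta$ and an absolute constant $D_1$. Starting from the bound $(1-\frac1{2000})k$ on $\omega(A_i)$, it divides $A_i$ into boxes of capacity at most $(1-\frac1{2000})k$. Their total $(D_1+75)$-weight, relative to $k$, is at most $(a_i/(\delta k))^{75}$.

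Let $c:=\theta^4/80$, and let $D_2$ be given by the inductive hypothesis for $p-1$ and $c$. Lemma~\ref{lem:iterate} applies to $B_i$ with $\tau=b_i/(1-c)\le\min(2b_i,(1-c)k)$. It divides $B_i$ into boxes of capacity at most $(1-c)k$, with total $(D_2+300)$-weight at most $(2b_i/k)^{300}$.

Both weight bounds have bounded sums over $i$, by Lemma~\ref{lem:decomp}. Theorem~\ref{thm:main} follows.
\end{proof}

\subsection{Organisation}
Sections~\ref{sec:cohesive}, \ref{sec:decomp}, and~\ref{sec:square} contain the proofs of Lemmas~\ref{lem:cohesive}, \ref{lem:decomp}, and~\ref{lem:square}, respectively. Section~\ref{sec:concl} lists some open problems.

\section{Cohesive inputs}\label{sec:cohesive}

Throughout this section we work in a $k$-input. Given a clique $K$, the \emph{list} of a vertex $z$ is $I(z):=K\setminus N(z)$. The \emph{distance} between $z$ and $z'$ is $|I(z)\sd I(z')|$.

\begin{lemma}\label{lem:lists}
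The following hold for every clique $K$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $w\text-x\text-x'$ is an induced path and $I(w)\cap I(x)\cap I(x')\ne\emptyset$, then $I(x)\cap I(x')\subseteq I(w)$.
\item If $xx'$ and $ww'$ are anticomplete edges and $i,j\in I(x)\cap I(w)$, possibly with $i=j$, then one of $I(x'),I(w')$ contains both $i$ and $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Adding a nonadjacent twin of a vertex preserves $P_5$-freeness. Do this for each vertex of $K$ in turn, and replace $K$ by the clique of new vertices. The lists are unchanged, so we may assume that $x,x',w,w'\notin K$.

For (a), if $i$ lies in all three lists and $j\in(I(x)\cap I(x'))\setminus I(w)$, then $i\text-j\text-w\text-x\text-x'$ is an induced $P_5$. If (b) fails, then $\{x,x',i,j,w',w\}$ is connected, and a shortest path in it from $x$ to $w$ has at least five vertices.
\end{proof}

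Next we bound the number of very different lists on a clique, when each of its vertices lies in a large clique of similar vertices.

\begin{lemma}\label{lem:pack}
Let $\rho\ge0$, and let $P$ be a clique with $|I(z)\setminus I(z')|>2\rho$ for all distinct $z,z'\in P$. Suppose that each $z\in P$ lies in a clique $Q_z$ whose vertices all have distance at most $\rho$ from $z$. Then
\[\sum_{z\in P}|Q_z|\,(|I(z)|-\rho)\le k^2.\]
\end{lemma}
\begin{proof}
Fix $i\in K$, and consider the pairs $(z,q)$ with $z\in P$, $q\in Q_z$, and $i\in I(z)\cap I(q)$. Let $(z,q)$ and $(z',q')$ be two of them with $z\ne z'$. We have $I(z)\cap I(q)\not\subseteq I(z')$, so $q\ne z'$, and Lemma~\ref{lem:lists}(a) shows that $z'$ is adjacent to $q$. Also $I(z')\cap I(q')\not\subseteq I(q)$, since more than $2\rho$ elements of $I(z')$ lie outside $I(z)$. In the same way, it follows that $q$ is distinct from and adjacent to $q'$.

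So the second coordinates of these pairs are distinct and form a clique, and there are at most $k$ pairs. Now sum over $i\in K$, noting that $|I(z)\cap I(q)|\ge|I(z)|-\rho$ for $q\in Q_z$.
\end{proof}

The main step is to separate, on-line, adjacent vertices with very different lists. The number of parts must not depend on $|K|$. As in Wagon's colouring of $2K_2$-free graphs~\cite{Wag}, we classify vertices by one or two nonneighbours in suitable cliques.

\begin{lemma}\label{lem:separate}
Let $\xi\in(0,1)$ and $r\ge1$, and fix a clique $K$ that has already arrived. Call $z,z'$ \emph{far} if both $|I(z)\setminus I(z')|$ and $|I(z')\setminus I(z)|$ exceed $\xi k$. Suppose that we are presented with a sequence of vertices in which every clique of pairwise far vertices has size at most $r$. Then we can partition them on-line into at most $16r^2/\xi^3$ groups, so that adjacent vertices in the same group have distance at most $6\xi k$.
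\end{lemma}
\begin{proof}\setcounter{claim}{0}
Sort the vertices by the value of $\lfloor|I(z)|/(\xi k)\rfloor$. There are at most $2/\xi$ values, so it suffices to handle the vertices with one value using $8r^2/\xi^2$ groups. Two such vertices that are not far have distance at most $3\xi k$.

A \emph{rival} of $z$ is an earlier one of these vertices that is adjacent to $z$ and far from $z$. Let $\Pi(z)$ be the set of pairs $(i,j)\in I(z)^2$ such that no rival of $z$ has both $i$ and $j$ in its list.

We maintain a growing set of vertices called \emph{centres}, and a growing family of \emph{guards}. A guard is a clique of pairwise far centres, and its last vertex is its \emph{leader}. There is one group for each centre, and one group $(W,u)$ for each guard $W$ and each $u\in W$. A vertex that becomes a centre on arrival is put in its own group. When $z$ arrives, apply the first of the following rules that fits.
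\begin{enumerate}[label=(R\arabic*)]
\item If some centre is not far from $z$, put $z$ in the group of that centre.
\item If $|\Pi(z)|<\xi^2k^2/2$, make $z$ a centre.
\item If no guard has a leader $w$ with $\Pi(w)\cap\Pi(z)\ne\emptyset$, make $z$ a centre and $\{z\}$ a guard.
\end{enumerate}
If none of these fits, let $W$ be a largest guard whose leader $w$ satisfies $\Pi(w)\cap\Pi(z)\ne\emptyset$. Since $w$ is far from $z$, the definition of $\Pi(z)$ shows that $w$ is not adjacent to $z$.
\begin{enumerate}[label=(R\arabic*),resume]
\item If $z$ has a nonneighbour $u\in W\setminus\{w\}$, put $z$ in $(W,u)$.
\item If $(W,w)$ contains no rival of $z$, put $z$ in $(W,w)$.
\item Otherwise choose a rival $z'$ of $z$ in $(W,w)$. Make $z$ and $z'$ centres, and make $(W\setminus\{w\})\cup\{z',z\}$ a guard. The vertex $z'$ stays in its group.
\end{enumerate}
The set in (R6) is a guard because $z$ and $z'$ are complete to $W\setminus\{w\}$, and (R1) applied to neither of them.

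\begin{claim}
Adjacent vertices in the same group have distance at most $6\xi k$.
\end{claim}
\begin{subproof}
This is clear for the group of a centre. It suffices to show that no group $(W,u)$ contains a vertex $z$ and a rival $z'$ of $z$. Let $w$ be the leader of $W$. If $u=w$, use (R5). Otherwise the edges $zz'$ and $wu$ are anticomplete, and $u$ is a rival of $w$. A pair in $\Pi(z)\cap\Pi(w)$ then contradicts Lemma~\ref{lem:lists}(b).
\end{subproof}

Let $n:=2r/\xi^2$.

\begin{claim}
At most $n$ guards are created.
\end{claim}
\begin{subproof}
Define the \emph{level} of a pair in $K^2$ to be the largest size of a guard whose leader $w$ has that pair in $\Pi(w)$, or $0$ if there is none. Levels are at most $r$. Creating a guard with leader $z$ raises the level of every pair in $\Pi(z)$, and there are at least $\xi^2k^2/2$ such pairs.
\end{subproof}

\begin{claim}
Rule \textup{(R2)} is applied at most $n$ times.
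\end{claim}
\begin{subproof}
The vertices to which (R2) applies are pairwise far. We may assume that there are at least two, so each has a list of size greater than $\xi k$. Let $z$ be one of them. For $i\in I(z)$, let $U_i(z)$ be the union of the sets $I(u)\cap I(z)$ over all rivals $u$ of $z$ with $i\in I(u)$. Then $(i,j)\in\Pi(z)$ exactly when $j\in I(z)\setminus U_i(z)$. Hence more than $\xi k/2$ elements $i\in I(z)$ satisfy
\begin{equation}\label{eq:good}
|I(z)\setminus U_i(z)|\le\xi k.
\end{equation}
For each such $i$, the set $U_i(z)$ is nonempty. Choose a rival $u$ of $z$ with $i\in I(u)$ that maximises $|I(u)\cap I(z)|$, and let $z$ \emph{mark} the pairs $(i,j)$ with $j\in I(z)\setminus I(u)$. Thus $z$ marks more than $\xi^2k^2/2$ pairs. It suffices to show that two vertices marking the same pair are adjacent, for then each pair is marked at most $r$ times.

Suppose that nonadjacent vertices $z_1,z_2$ both mark $(i,j)$, through the rivals $u_1,u_2$. Since $j$ is in the lists of $z_1,z_2$ but not of $u_1,u_2$, Lemma~\ref{lem:lists}(b) shows that the edges $z_1u_1$ and $z_2u_2$ are not anticomplete. Up to symmetry, either $z_1\text-u_1\text-z_2$ or $z_1\text-u_1\text-u_2\text-z_2$ is an induced path; call it $R$. All lists on $R$ contain $i$. Applying Lemma~\ref{lem:lists}(a) along $R$, we see that they all contain $J:=I(z_1)\cap I(u_1)$.

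Let $u$ be any rival of $z_1$ with $i\in I(u)$. We show that $I(u)\cap I(z_1)\subseteq I(z_2)$. If $J\subseteq I(u)$, then $I(u)\cap I(z_1)=J$ by the choice of $u_1$, and we are done. Otherwise $u$ is not on $R$, and by Lemma~\ref{lem:lists}(a) it is mixed on no edge of $R$. So $u$ is adjacent to $z_2$, and Lemma~\ref{lem:lists}(a) applied to $z_2\text-u\text-z_1$ gives the inclusion.

Therefore $U_i(z_1)\subseteq I(z_2)$. By~\eqref{eq:good}, $z_1$ and $z_2$ are not far, a contradiction.
\end{subproof}

Each guard introduces at most two centres, so there are at most $3n$ centres. The number of groups is at most $3n+rn\le8r^2/\xi^2$, as required for Lemma~\ref{lem:separate}.
\end{proof}

We can now combine the scales.

\begin{proof}[Proof of Lemma~\ref{lem:cohesive}]\setcounter{claim}{0}
Let $\eta:=\eps/10$. We maintain a clique $K$, initially empty. After each arrival, as long as the current graph has a clique $Z$ with $|Z|>(1+\eta)|U|$, where $U:=\bigcup_{x\in Z}I(x)$, we replace $K$ by the clique $(K\setminus U)\cup Z$. Call $|U|+|Z|$ the \emph{cost} of this exchange. It increases $|K|$ by at least $\eta|Z|/2$ and costs at most $2|Z|$. So the total cost of all exchanges is at most $4k/\eta$.

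Let $K_z$ be the clique obtained once the exchanges following the arrival of $z$ are finished, and let $I_z$ denote lists in $K_z$. Every clique $Z$ present at that time satisfies
\begin{equation}\label{eq:hall}
|Z|\le(1+\eta)\Bigl|\bigcup_{x\in Z}I_z(x)\Bigr|.
\end{equation}

Let $\ell\ge0$ be least such that $\eta^{2^\ell}k\le1$, and put $y_h:=\eta^{2^{\ell-h}}$ for $0\le h\le\ell$. Thus $y_h=y_{h+1}^2$ for $h<\ell$, and $y_\ell=\eta\le10^{-3}$. Put $\rho_0:=0$ and $\rho_{h+1}:=y_h^4k$. Then $\rho_h\le y_h^8k$ for all $h\le\ell$.

A vertex $z$ passes through \emph{stages} $0,1,\ldots,\ell$ until it is put in a box. We ensure that if $z$ reaches stage $h$, then:
\begin{enumerate}[label=(\roman*)]
\item for each $g\le h$, there is a clique containing $z$, of size at least $y_gk$, whose vertices have distance at most $\rho_g$ from $z$ with respect to $K_z$; and
\item $|I_z(z)|\ge y_hk/4$.
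\end{enumerate}
For $h=0$, the clique $\{z\}$ gives (i), and \eqref{eq:hall} gives (ii).

We now describe stage $h$. Write $y:=y_h$ and $c:=y^8k$. Divide time into \emph{epochs}. Each epoch has a reference clique $K^*$, equal to $K_z$ for its first vertex $z$. A new epoch begins with the first vertex $z$ for which the exchanges leading from $K^*$ to $K_z$ have total cost greater than $c$. There are at most $1+4k/(\eta c)\le5y^{-9}$ epochs. Within an epoch, at most $c$ vertices belong to some but not all of the cliques $K_z$.

In each epoch, apply Lemma~\ref{lem:separate} with $K^*$ and $\xi:=y^5$ to the vertices that reach stage $h$. By (i), each of them lies in a clique of size at least $yk$ whose vertices have distance at most $2c$ from it with respect to $K^*$. Let $P$ be a clique of at least two pairwise far such vertices. Lemma~\ref{lem:pack} with $\rho=2c$ gives $|P|\cdot yk\cdot(y^5k-2c)\le k^2$. So we may take $r:=2y^{-6}$, and the total number of groups over all epochs is at most
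\[5y^{-9}\cdot16\cdot4y^{-12}\cdot y^{-15}\le y^{-37}.\]

Each group has its own box. If $h=\ell$, put $z$ in the box of its group. If $h<\ell$, do the same unless this would create a clique of size greater than $y_{h+1}k$ in that box; in that case send $z$ to stage $h+1$.

\begin{claim}\label{claim:chain}
Let $Z$ be a clique within one group of stage $h$, with last vertex $z$. Then
\[\Bigl|\bigcap_{x\in Z}I_z(x)\Bigr|\ge\frac{|Z|}{1+\eta}-2yk.\]
\end{claim}
\begin{subproof}
Take lists $I$ and distances with respect to the intersection of the cliques $K_x$, over all vertices $x$ of the epoch up to $z$. Restricting lists does not increase distances, so (i) still holds for every $x\in Z$. Also $|I(x)|\ge yk/4-c$, and any two vertices of $Z$ have distance at most $6y^5k\le\rho_{h+1}$.

Define $Z=P_{-1}\supseteq P_0\supseteq\cdots\supseteq P_h$ as follows. Go through $P_{g-1}$ in nonincreasing order of list size, and keep $x$ in $P_g$ if $|I(x)\setminus I(x')|>2\rho_g$ for all previously kept $x'$. Because of the order, also $|I(x')\setminus I(x)|>2\rho_g$. Since $|I(x)|-\rho_g\ge yk/8\ge y_gk/8$, Lemma~\ref{lem:pack} gives $|P_g|\le8y_g^{-2}$.

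Every list from $P_{g-1}$ is contained in a list from $P_g$, apart from at most $2\rho_g$ elements. Every list from $P_h$ is contained in $I(z)$, apart from at most $\rho_{h+1}$ elements. As $\rho_0=0$, we obtain
\[\Bigl|\bigcup_{x\in Z}I(x)\setminus I(z)\Bigr|\le\sum_{g=0}^h2\rho_{g+1}|P_g|\le16k\sum_{g=0}^hy_g^2\le32y^2k.\]
Repeating the construction in nondecreasing order of list size, and considering the complements of the lists, gives $|I(z)\setminus\bigcap_{x\in Z}I(x)|\le32y^2k$.

So the union and the intersection of the lists of $Z$ differ in at most $64y^2k\le yk$ elements. Passing to $K_z$ adds at most $c\le yk$ elements to the union. The claim now follows from~\eqref{eq:hall}.
\end{subproof}

Suppose that $z$ is sent to stage $h+1$ because of a clique $Z$. The vertices of $Z$ have distance at most $6y^5k+c\le\rho_{h+1}$ from $z$ with respect to $K_z$, so (i) holds for $h+1$. Claim~\ref{claim:chain} gives $|I_z(z)|\ge y_{h+1}k/2-2y_{h+1}^2k\ge y_{h+1}k/4$, which is (ii).

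Suppose that a box of stage $\ell$ contains a clique $Z$ with $|Z|>(1-\eta)k$. By Claim~\ref{claim:chain}, the lists of $Z$ have at least $(1-4\eta)k$ common elements. These form a clique, which is disjoint from $Z$ since $|Z|\ge2$, and is anticomplete to $Z$. This is impossible in an $\eps$-cohesive input. Hence the boxes of stage $\ell$ can be given capacity $(1-\eta)k$.

Finally, each stage $h<\ell$ has at most $y_{h+1}^{-74}$ boxes, of capacity $y_{h+1}k$. So the $75$-weight is at most $\sum_{h<\ell}y_{h+1}+\eta^{-37}\le1+\eta^{-37}$. This completes the proof of Lemma~\ref{lem:cohesive}.
\end{proof}

\section{Decomposing into cohesive classes}\label{sec:decomp}

The difficulty in Lemma~\ref{lem:decomp} is that two classes with different labels may later be joined up. We therefore define the labels by connectivity inside a set $O$, chosen so that separations in $O$ are never destroyed. Vertices strongly attached to two differently labelled parts of $O$ receive a second kind of label.

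\begin{proof}[Proof of Lemma~\ref{lem:decomp}]\setcounter{claim}{0}
Put
\[\mu:=\gamma/10,\quad\theta:=\min(\mu^2,10^{-12}),\quad k_0:=2\theta^{-5},\quad\beta:=\lceil(1-\theta^5)k\rceil,\quad m:=\lceil k/4\rceil.\]

\medskip\noindent\textbf{Seeds and clusters.}
We build $O$ on-line. A \emph{seed} is a clique of size $\beta$ in $O$. When $z$ arrives, we check whether it has at most $\theta k$ nonneighbours in some existing seed. If so, we choose such a seed $S_z$ and keep $z$ out of $O$. If not, we add $z$ to $O$. No vertex of $O$ is complete to an earlier seed, so $\omega(O)\le\beta\le(1-\theta^5/2)k$.

For $j\in[5]$, a \emph{$j$-cut} is a set $T\subseteq O$ with $\omega(T)\le\theta^jk$. For every seed $S$, the nonempty clique $S\setminus T$ lies in one component of $O\setminus T$. We say that $T$ \emph{separates} two seeds if these components differ. Being separated by no $j$-cut is an equivalence relation on seeds, and we call its classes \emph{$j$-clusters}. Each $j$-cluster is contained in a $(j+1)$-cluster. By a \emph{cluster} we mean a $1$-cluster.

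\begin{claim}
Whether two seeds lie in the same $j$-cluster does not change as vertices arrive.
\end{claim}
\begin{subproof}
A $j$-cut separating two seeds restricts to such a cut at any earlier time when both exist. Conversely, let $T$ separate $S$ and $S'$, and let $z$ be the next vertex. If $z$ has neighbours in both of the relevant components of $O\setminus T$, then it is complete to $S\setminus T$ or to $S'\setminus T$ by Lemma~\ref{lem:mixed}(a). In that case $z$ is not added to $O$. So $T$ still separates $S$ and $S'$.
\end{subproof}

Thus for $z\notin O$ and $j\in[4]$ we can assign on-line the label $\lambda_j(z)$, the $j$-cluster containing $S_z$. A vertex outside $O$ \emph{touches} a seed if it has more than $\theta k$ neighbours in it, and \emph{holds} the seed if it has at least $\mu k$ neighbours in it. A vertex touches every seed that it holds, and $z$ holds $S_z$.

\begin{claim}\label{claim:two}
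Let $Z$ be a clique disjoint from $O$, and let $j\in[5]$. Of any two distinct $j$-clusters, one has the property that at most $4\theta^jk$ vertices of $Z$ touch a seed in it.
\end{claim}
\begin{subproof}
Take a $j$-cut $T$ separating a seed of one from a seed of the other. There are distinct components $C,C'$ of $O\setminus T$ such that $S\setminus T\subseteq C$ for all seeds $S$ of the first $j$-cluster, and $S\setminus T\subseteq C'$ for all seeds $S$ of the second. Each of $C,C'$ has clique number at least $(1-2\theta^j)k$. So at most $4\theta^jk$ vertices of $Z$ are complete to $C$ or to $C'$.

If the claim fails, there are $z,z'\in Z$, complete to neither component, with $z$ mixed on $C$ and $z'$ mixed on $C'$. By Lemma~\ref{lem:mixed}(a), $z$ is anticomplete to $C'$ and $z'$ is anticomplete to $C$. Then $z$ is mixed on both $C$ and $C'\cup\{z'\}$, contrary to the same lemma.
\end{subproof}

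\begin{claim}\label{claim:coh}
For $j\in[4]$, every class of $\lambda_j$ is $\frac12\theta^j$-cohesive.
\end{claim}
\begin{subproof}
Suppose that a class contains anticomplete cliques $Z,Z'$ of size at least $(1-\frac12\theta^j)k$. Apply Lemma~\ref{lem:mixed}(b) in $O\cup Z\cup Z'$ to get a $j$-cut $T$. Any $z\in Z$ has a neighbour in $S_z\setminus T$, and any $z'\in Z'$ has a neighbour in $S_{z'}\setminus T$. So $T$ separates $S_z$ and $S_{z'}$, a contradiction.
\end{subproof}

Call $z\notin O$ a \emph{link} if, on arrival, it holds a seed outside the cluster $\lambda_1(z)$. Let $B$ be the set of vertices outside $O$ that are not links.

\medskip\noindent\textbf{The sets $B_i$.}
The new labelling of $B$ is $\lambda_1$.

\begin{claim}
The labelling $\lambda_1$ of $B$ is $(p-1)$-rooted.
\end{claim}
\begin{subproof}
Suppose that $z_1\text-\cdots\text-z_{p-1}$ is an induced path in $B$, where $z_1$ arrives first and $\lambda_1(z_i)\ne\lambda_1(z_1)$ for all $i\ge2$. For $i\ge2$, the vertex $z_i$ is not a link, so it has fewer than $\mu k$ neighbours in $S_{z_1}$. At most $\theta k$ vertices of $S_{z_1}$ are nonadjacent to $z_1$. By the bound on the span, at most $(1-\gamma)k$ vertices of $S_{z_1}$ share their original label with one of $z_1,\ldots,z_{p-1}$.

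Since $(3\mu+\theta+1-\gamma)k<\beta$, some $q\in S_{z_1}$ avoids all these exceptions. Then $q\text-z_1\text-\cdots\text-z_{p-1}$ is an induced path, $q$ arrives first, and its original label differs from the others. This is impossible, as the original labelling is $p$-rooted.
\end{subproof}

For each $j\in[4]$, run the given scheme for $\eps=\frac12\theta^j$ separately on every class of $\lambda_j$ in $B$. This is allowed by Claim~\ref{claim:coh}. Each vertex of $B$ thereby receives four box numbers. For a quadruple $i$ of box numbers, let $B_i$ be the set of vertices receiving it. If the four capacities are $t_1,\ldots,t_4$, put
\[b_i:=\min\bigl(4t_1,4t_2,4t_3,4t_4,(1-\theta^4/40)k\bigr).\]
Since $(b_i/k)^{4E}\le\prod_{j\in[4]}(4t_j/k)^E$, we have $\sum_i(b_i/k)^{4E}\le(4^EM)^4$.

\begin{claim}
The labelling $\lambda_1$ of $B_i$ has span at most $b_i$.
\end{claim}
\begin{subproof}
Let $Z\subseteq B_i$ be a clique with at most four labels. Each class of $\lambda_1$ lies in a class of $\lambda_j$, so $|Z|\le4t_j$ for all $j\in[4]$. For the last bound we may assume that $|Z|>k/2$. Then some cluster $X$ is the label of more than $k/8$ vertices of $Z$.

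For each of the at most three other labels $X'$, there is at most one $j\in[4]$ such that $X,X'$ lie in the same $(j+1)$-cluster but in different $j$-clusters. Choose $j\in[4]$ for which this happens for no $X'$. If $X'$ is not in the same $j$-cluster as $X$, then it is not in the same $(j+1)$-cluster either. By Claim~\ref{claim:two}, it is then the label of at most $4\theta^{j+1}k$ vertices of $Z$. Hence
\[|Z|\le t_j+12\theta^{j+1}k\le(1-\theta^j/20+12\theta^{j+1})k\le(1-\theta^4/40)k.\qedhere\]
\end{subproof}

\medskip\noindent\textbf{Spiders.}
It remains to deal with the links. A \emph{spider} is a clique $W$ of $m$ vertices outside $O$, together with a seed $R_w$ held by $w$ for each $w\in W$, such that each cluster contains $R_w$ for at most $4\theta k$ vertices $w$. A \emph{random leg} of $W$ is an edge $ws$ obtained by choosing $w\in W$ uniformly, and then $s\in N(w)\cap R_w$ uniformly. For $v\notin O$, let $\pi(v,W)$ be the probability that $v$ is adjacent to $s$.

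\begin{claim}\label{claim:moment}
If $W$ is a spider and $Z$ is a clique disjoint from $O$, then $\sum_{v\in Z}\pi(v,W)^2\le50\theta k$.
\end{claim}
\begin{subproof}
Let $\sigma(v)$ be the proportion of $w\in W$ such that $v$ touches $R_w$. Choose $w,w'\in W$ independently and uniformly. The seeds $R_w,R_{w'}$ lie in the same cluster with probability at most $16\theta$. If they do not, then at most $4\theta k$ vertices of $Z$ touch both, by Claim~\ref{claim:two}. So $\sum_{v\in Z}\sigma(v)^2\le20\theta k$. Moreover $\pi(v,W)\le\sigma(v)+\theta/\mu\le\sigma(v)+\sqrt\theta$. Hence $\pi(v,W)^2\le2\sigma(v)^2+2\theta$, and the claim follows.
\end{subproof}

Two legs $ws$ and $w's'$ are \emph{loose} if they are disjoint and no edge joins them, except possibly $ww'$. Let $\kappa:=10^{-4}$.

\begin{claim}\label{claim:loose}
Independent random legs of two spiders $W,W'$, not necessarily distinct, are loose with probability at least $1-\kappa$.
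\end{claim}
\begin{subproof}
By Claim~\ref{claim:moment} and the Cauchy--Schwarz inequality, each of $ws'$ and $w's$ is an edge with probability at most $\sqrt{200\theta}\le15\sqrt\theta$. We have $w=w'$ with probability at most $1/m\le\sqrt\theta$. The two seeds lie in the same cluster with probability at most $16\theta\le\sqrt\theta$.

If the seeds lie in different clusters, fix a $1$-cut separating them. Each of $s,s'$ belongs to it with probability at most $\theta/\mu\le\sqrt\theta$. When neither does, they are distinct and nonadjacent. The total probability of failure is at most $34\sqrt\theta\le\kappa$.
\end{subproof}

Let $e(W,W')$ be the probability that independent uniform vertices of $W$ and $W'$ are adjacent. Call $W,W'$ \emph{similar} if $e(W,W')\ge1-12\kappa$.

\begin{claim}\label{claim:similar}
Similarity is an equivalence relation on spiders. If $W,W'$ are not similar, then $e(W,W')\le12\kappa$.
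\end{claim}
\begin{subproof}
If three legs $ws,w's',w''s''$ are pairwise loose, then $w\text-w'\text-w''$ is not an induced path, since $s$ and $s''$ would extend it to an induced $P_5$.

Take independent random legs, two of $W$ and two of $W'$, starting at $w_1,w_2$ and $w_1',w_2'$. If they are pairwise loose and $w_1w_1'$ is an edge, then these four vertices form a clique. So $e:=e(W,W')$ satisfies $e(1-e)\le6\kappa$, and thus $e\le12\kappa$ or $e\ge1-12\kappa$.

Claim~\ref{claim:loose} gives $e(W,W)\ge1-\kappa$. If $W'$ is similar to both $W$ and $W''$, then the first observation gives $e(W,W'')\ge1-24\kappa-3\kappa$, so $W$ and $W''$ are similar.
\end{subproof}

\medskip\noindent\textbf{The sets $L$ and $A_i$.}
Call a link $z$ \emph{anchored} if it is complete to a spider $W_z$ with $\pi(z,W_z)\le\frac12$, whose vertices and seeds all arrived before $z$. Its new label is the similarity class of $W_z$. Similarity depends only on the two spiders, so this label can be assigned on-line. Let $A$ be the set of anchored links, and let $L$ be the set of the other links.

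\begin{claim}
$\omega(L)\le k/2$.
\end{claim}
\begin{subproof}
Let $Z\subseteq L$ be a clique with $|Z|\ge m$. By Claim~\ref{claim:two}, there is at most one cluster whose seeds are touched by more than $4\theta k$ vertices of $Z$. Each vertex of $Z$, being a link, holds on arrival a seed outside that cluster. With these seeds, the first $m$ vertices of $Z$ form a spider $W$. Every later vertex $z$ of $Z$ has $\pi(z,W)>\frac12$, since it is not anchored. Claim~\ref{claim:moment} gives $|Z|\le m+200\theta k\le k/2$.
\end{subproof}

\begin{claim}\label{claim:acoh}
Every class of $A$ is $\frac1{100}$-cohesive.
\end{claim}
\begin{subproof}
Otherwise take anticomplete cliques $Z,Z'$ of size at least $0.99k$ in one class, and a set $T$ with $\omega(T)\le k/50$ as in Lemma~\ref{lem:mixed}(b). For $z\in Z$ and $z'\in Z'$, the sets $W_z\setminus T$ and $W_{z'}\setminus T$ are anticomplete. So $e(W_z,W_{z'})\le2k/(50m)\le4/25$, although these spiders are similar.
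\end{subproof}

For $z\in A$, let $f_z$ be a random leg $ws$ of $W_z$, conditioned on $s$ being nonadjacent to $z$. Choose these legs independently. Then $z$ is mixed on $f_z$.

Let $z,z'\in A$ have different labels. The conditioning events have probability at least $\frac12$. So by Claims~\ref{claim:loose} and~\ref{claim:similar}, the legs $f_z,f_{z'}$ are anticomplete with probability at least $1-52\kappa$. When they are, $z\notin f_{z'}$, and Lemma~\ref{lem:mixed}(a) shows that $z$ is complete or anticomplete to $f_{z'}$. Write $z\to z'$ in the first case. Moreover,
\begin{equation}\label{eq:arc}
\text{if $f_z,f_{z'}$ are anticomplete and $z,z'$ are adjacent, then $z\to z'$ or $z'\to z$,}
\end{equation}
for otherwise $z$ is mixed on the anticomplete connected sets $f_z$ and $f_{z'}\cup\{z'\}$.

\begin{claim}\label{claim:cross}
Every clique $Z\subseteq A$ has all but at most $k/2000$ of its vertices in one class.
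\end{claim}
\begin{subproof}
If $z,z'\in Z$ have different labels, then~\eqref{eq:arc} gives
\[2\pi(z,W_{z'})+2\pi(z',W_z)\ge1-52\kappa>4/5.\]
So one of the two probabilities exceeds $\frac15$. For fixed $z'$, Claim~\ref{claim:moment} shows that at most $1250\theta k$ vertices $z\in Z$ have $\pi(z,W_{z'})>\frac15$. Hence $Z$ has at most $1250\theta k|Z|$ pairs with different labels. If its largest class has size $a$, it has at least $|Z|(|Z|-a)/2$ such pairs. Thus $|Z|-a\le2500\theta k\le k/2000$.
\end{subproof}

\begin{claim}\label{claim:sf}
The labelling of $A$ is square-free.
\end{claim}
\begin{subproof}
Suppose that $z_1\text-z_2\text-z_3\text-z_4\text-z_1$ is an induced cycle with four different labels. Since $6\cdot52\kappa<1$, we can fix pairwise anticomplete legs $f_i:=f_{z_i}=w_is_i$.

First suppose that $z_1\to z_2$ and $z_3\to z_2$. Then $z_3\to z_1$, for otherwise $z_1$ is mixed on the anticomplete connected sets $f_1$ and $f_2\cup\{z_3\}$. Likewise $z_1\to z_3$. But now $s_1\text-z_3\text-w_2\text-z_1\text-s_3$ is an induced $P_5$. So each vertex receives an arrow from at most one of its two neighbours on the cycle. By~\eqref{eq:arc}, we may assume that $z_1\to z_2\to z_3\to z_4\to z_1$, and that none of the four reverse arrows is present.

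The set $f_2\cup\{z_2\}\cup f_3$ is connected and anticomplete to $f_1$. So $z_1$ is complete to it, and $z_1\to z_3$. By symmetry, $z_2\to z_4$. Then $f_2\cup\{z_2\}\cup f_4$ is also connected and anticomplete to $f_1$. Hence $z_1\to z_4$, a contradiction.
\end{subproof}

By Claim~\ref{claim:acoh}, we can run the given scheme for $\eps=\frac1{100}$ separately on every class of $A$. Let $a_i\le(1-\frac1{1000})k$ be its $i$th capacity, and let $A_i$ be the union of all the $i$th boxes. The labelling of $A_i$ has width at most $a_i$, and it is square-free by Claim~\ref{claim:sf}. Claim~\ref{claim:cross} gives $\omega(A_i)\le(1-\frac1{2000})k$. All the conclusions of Lemma~\ref{lem:decomp} now hold.
\end{proof}

\section{Square-free labellings}\label{sec:square}

For a cohesive input with a square-free labelling of small width, a bounded number of boxes suffices. The reason is that the neighbourhoods of one clique in another are almost nested.

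\begin{lemma}\label{lem:sqcoh}
Let $\eps\in(0,\frac1{100}]$, $t\ge1$, and $k\ge20t/\eps$. The $\eps$-cohesive $k$-inputs carrying a square-free labelling of width at most $t$ have a scheme with at most $30/\eps$ boxes, each of capacity $(1-\eps/10)k$.
\end{lemma}
\begin{proof}
Let $\eta:=\eps/10$, so that $t\le\eta k/2$. Use a single box until a vertex arrives that creates a clique $Q$ with $|Q|>(1-\eta)k$. Then partition $Q$ into at most $1/\eta+1$ \emph{chunks} of size at most $2\eta k$, keeping vertices with the same label together.

For that vertex and each later vertex $z$, choose a chunk $C$ such that no vertex of $R:=Q\setminus C$ has the label of $z$. The box of $z$ is determined by $C$ and by whether $z$ has at least $3\eta k$ neighbours in $R$. There are at most $2/\eta+3\le30/\eps$ boxes in all.

Suppose that one of these later boxes contains a clique $Z$ with $|Z|>(1-\eta)k$. No label occurs in both $Z$ and $R$. Form a zero-one matrix with rows $Z$ and columns $R$. If the vertices of the box have at least $3\eta k$ neighbours in $R$, let a one record adjacency; otherwise let it record nonadjacency. A $2\times2$ permutation submatrix corresponds to an induced four-cycle. Hence its two rows or its two columns have the same label.

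Let $z^*$ be a row with the fewest ones. A \emph{defect} is a zero entry $(z,u)$ such that $(z^*,u)$ is a one and $z,z^*$ have different labels. In that case row $z$ also has a one in some column where $z^*$ has a zero. It follows that all columns in which rows $z$ and $z^*$ differ have the label of $u$.

If two defects $(z,u)$ and $(z',u')$ had different row labels and different column labels, then $(z,u')$ and $(z',u)$ would be ones. This would give a forbidden submatrix. So we can remove all defects by deleting the rows with one label and the columns with one label. Delete also the rows with the label of $z^*$. We have deleted at most $2t$ rows and $t$ columns, and every remaining row has a one in every remaining column where $z^*$ has a one.

If ones record adjacency, we obtain a clique of size greater than $(1-\eta)k-2t+3\eta k-t>k$, which is impossible. If they record nonadjacency, then $z^*$ has more than $(1-6\eta)k$ ones. We obtain anticomplete cliques of sizes greater than $(1-2\eta)k$ and $(1-7\eta)k$, contrary to cohesiveness.
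\end{proof}

We remove the assumption of cohesiveness by applying Lemma~\ref{lem:decomp} with $E=0$.

\begin{proof}[Proof of Lemma~\ref{lem:square}]
We prove the following by induction on $p\in\{2,3,4,5\}$.
\begin{quote}
For every $\gamma\in(0,\frac12]$ there exists $\delta>0$ such that, for all $t\ge1$ and $k\ge t/\delta$, the $k$-inputs carrying both a square-free labelling of width at most $t$ and a $p$-rooted labelling of span at most $(1-\gamma)k$ have a scheme with at most $1/\delta$ boxes, each of capacity $(1-\delta)k$.
\end{quote}
For $p=2$, one box suffices, with $\delta=\gamma$.

Let $p\ge3$, take $\theta,k_0$ from Lemma~\ref{lem:decomp}, and require that $\delta\le\min(1/k_0,\theta^4/40)$. Let $\F$ be the hereditary family of $k$-inputs carrying a square-free labelling of width at most $t$. By Lemma~\ref{lem:sqcoh}, we may apply Lemma~\ref{lem:decomp} to $\F$ with $E=0$ and $M=60\theta^{-4}$. It produces $O$, $L$, at most $M$ sets $A_i$, and at most $M^4$ sets $B_i$.

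Each of $O$, $L$, and the $A_i$ has clique number at most $(1-\theta^5/2)k$, and becomes one box. Each $B_i$ inherits the square-free labelling of the input, and also has a $(p-1)$-rooted labelling of span at most $(1-\theta^4/40)k$. So the inductive hypothesis, with $\theta^4/40$ in place of $\gamma$, applies to every $B_i$. Taking $\delta$ small enough in terms of $p$ and $\gamma$ completes the induction.

Finally take $p=5$ and $\gamma=\frac12$, and decrease $\delta$ so that $\delta\le\frac18$. Then $k\ge8$, and the labelling with all labels different is $5$-rooted with span at most $4\le k/2$. This yields Lemma~\ref{lem:square}.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

Together with the result of~\cite{GL88} for $P_6$, Theorem~\ref{thm:online} gives a dichotomy. The $P_t$-free graphs have a polynomial on-line binding function if $t\le5$, and have no on-line binding function if $t\ge6$.

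The exponent produced by our proof is enormous, and we have not tried to estimate it. The best lower bound known to us remains the quadratic one of~\cite{Cie}.

\begin{problem}
Can $P_5$-free graphs be coloured on-line with $O(\omega^2)$ colours?
\end{problem}

Our algorithm searches for large cliques and for cuts of small clique number, and we do not know how to make it efficient.

\begin{problem}
Can the conclusion of Theorem~\ref{thm:online} be achieved by an algorithm that spends polynomial time on each vertex?
\end{problem}

\begin{thebibliography}{99}
\bibitem{Cie} I.~Cie\'slik, On-line graph coloring of $P_5$-free graphs, \emph{Acta Inform.} 45 (2008), 79--91.
\bibitem{Gya} A.~Gy\'arf\'as, Problems from the world surrounding perfect graphs, \emph{Zastos. Mat.} 19 (1987), 413--441.
\bibitem{GL88} A.~Gy\'arf\'as and J.~Lehel, On-line and first fit colorings of graphs, \emph{J. Graph Theory} 12 (1988), 217--227.
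\bibitem{GL91} A.~Gy\'arf\'as and J.~Lehel, Effective on-line coloring of $P_5$-free graphs, \emph{Combinatorica} 11 (1991), 181--184.
\bibitem{HZ} S.~Huang and Y.~Zhou, Polynomial $\chi$-boundedness of $P_7$-free graphs, arXiv:2612.34094.
\bibitem{KPT} H.~A.~Kierstead, S.~G.~Penrice, and W.~T.~Trotter, On-line and first-fit coloring of graphs that do not induce $P_5$, \emph{SIAM J. Discrete Math.} 8 (1995), 485--498.
\bibitem{Ngu} T.~H.~Nguyen, Polynomial $\chi$-boundedness for excluding $P_5$, arXiv:2512.24907.
\bibitem{NSS} T.~Nguyen, A.~Scott, and P.~Seymour, Induced subgraph density. VII. The five-vertex path, arXiv:2312.15333.
\bibitem{SSS} A.~Scott, P.~Seymour, and S.~Spirkl, Polynomial bounds for chromatic number. IV. A near-polynomial bound for excluding the five-vertex path, \emph{Combinatorica} 43 (2023), 845--852.
\bibitem{Wag} S.~Wagon, A bound on the chromatic number of graphs without certain induced subgraphs, \emph{J. Combin. Theory Ser. B} 29 (1980), 345--346.
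\bibitem{ZHZ} Y.~Zhou, S.~Huang, and Y.~Zhou, A quasi-polynomial chromatic bound for graphs with no long induced path, arXiv:2612.30631.
\end{thebibliography}

\end{document}
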